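\documentclass[preprint,1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{ex}{Example}
\newtheorem{exs}[ex]{Examples}
\newtheorem{rem}{Remark}
\newtheorem{rems}[rem]{Remarks}

\DeclareMathOperator{\id}{id}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\begin{frontmatter}
\title{Unique products in amenable groups and in structure groups of solutions of the Yang-Baxter equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an amenable group has the unique product property if and only if it is left-orderable. Hence, the structure group of a finite involutive non-degenerate solution of the Yang-Baxter equation has the unique product property exactly when the solution is multipermutation, which settles a problem of Vendramin. Both facts follow from a min-max theorem: for an amenable group $G$ and an integer $k\geq 1$, every product $AB$ of non-empty finite subsets contains an element with at most $k$ factorizations if and only if $G$ admits a left-invariant partial order of width at most $k$. The order is built from finite subsets, which can be viewed as the idempotents of a weak brace attached to $G$. In addition, we determine the least such $k$ for finitely generated virtually abelian groups.
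\end{abstract}
\end{frontmatter}

\section*{Introduction}

The study of set-theoretic solutions of the Yang-Baxter equation was proposed by Drinfel'd \cite{Dr92}, and it has been tied to group theory since the papers of Gateva-Ivanova and Van den Bergh \cite{GaVa98} and of Etingof, Schedler, and Soloviev \cite{ESS99}. A \emph{solution} is a pair $(X,r)$, with $X$ a non-empty set and $r(x,y)=(\sigma_x(y),\tau_y(x))$ a map from $X\times X$ into itself, such that
\begin{align*}
(r\times\id_X)(\id_X\times r)(r\times\id_X)=(\id_X\times r)(r\times\id_X)(\id_X\times r).
\end{align*}
It is \emph{non-degenerate} if all the maps $\sigma_x$ and $\tau_y$ are bijective, and \emph{involutive} if $r^2=\id$. Its \emph{structure group} is
\begin{align*}
G(X,r)=\langle\, X \mid xy=\sigma_x(y)\tau_y(x),\ x,y\in X\,\rangle.
\end{align*}
For finite involutive non-degenerate solutions, $G(X,r)$ is torsion-free and virtually abelian, that is, it is a Bieberbach group. Moreover, it is the multiplicative group of a brace in the sense of Rump \cite{Ru07}.

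A group has the \emph{unique product property} if, for all non-empty finite subsets $A$ and $B$, some element can be written in exactly one way as $ab$, with $a\in A$ and $b\in B$. This is the classical sufficient condition for Kaplansky's unit and zero divisor conjectures. Torsion-free groups without it were found by Rips and Segev \cite{RiSe87}, Promislow \cite{Pr88}, and Carter \cite{Ca14}, among others, and Promislow's group later gave Gardam's counterexample to the unit conjecture \cite{Ga21}. By results of Burns and Hale \cite{BuHa72} and of Bowditch \cite{Bo00}, every group satisfies
\begin{align*}
\text{locally indicable}\ \Rightarrow\ \text{left-orderable}\ \Rightarrow\ \text{diffuse}\ \Rightarrow\ \text{unique products}.
\end{align*}
For amenable groups, the first arrow was reversed by Witte Morris \cite{Mo06} and the second by Linnell and Witte Morris \cite{LiMo14}. Kionke and Raimbault \cite{KiRa16} characterized the diffuse Bieberbach groups and asked whether the third arrow can be reversed. To our knowledge, this has remained open even for Bieberbach groups.

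Structure groups are a natural test for this question. If $(X,r)$ is finite, involutive, and non-degenerate, then $G(X,r)$ is left-orderable exactly when $(X,r)$ is a multipermutation solution \cite{JeOk05,Ch16,BaCeVe18}, and Lebed and Vendramin \cite{LeVe19} showed that the same condition characterizes diffuseness. Vendramin \cite{Ve19} then asked whether the structure group of an irretractable involutive solution can have the unique product property. Negative answers were known for individual solutions: Jespers and Okni\'nski \cite[Example 8.2.14]{JeOk07} found Promislow's group inside one such structure group, and Acri, Lutowski, and Vendramin \cite{AcLuVe20} treated many small solutions by means of an algorithm which detects this subgroup.

\smallskip

In this paper, we reverse the third arrow for all amenable groups and we solve Vendramin's problem for all finite solutions. More precisely, denote by $u(G)$ the least $k$ such that every product $AB$ of non-empty finite subsets of $G$ contains an element with at most $k$ factorizations, and by $w(G)$ the least width of a left-invariant partial order on $G$. Our main result is that
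\begin{align*}
u(G)=w(G)\qquad\text{for every amenable group } G.
\end{align*}
The case in which the common value is $1$ says that amenable unique product groups are left-orderable.\\
Our argument can be phrased in terms of the idea of Catino, Mazzotta, Miccoli, and Stefanelli \cite{CMMS22} of replacing the two groups of a skew brace by inverse semigroups. The resulting structures, called \emph{weak braces}, may have many idempotents, and their maps $\lambda_a$ may move them. We apply the semidirect product of \cite{CMMS22} to $G$ and to the semilattice of its finite subsets, so that finite subsets become idempotents and translation becomes the $\lambda$-action. We then show that two suitably minimal idempotents which overlap in at most $k$ points satisfy an exact counting identity. Inclusion-exclusion in the semilattice and compactness turn this identity into a partial order of width at most $k$. The passage to minimal sets is inspired by the familiar fact that a minimal dense graph has large minimum degree, and by Hamidoune's isoperimetric method \cite{Ha96}.

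\smallskip

Finally, we give a recursive formula for $u(G)$ when $G$ is finitely generated and virtually abelian. For a finite involutive non-degenerate solution which is not multipermutation, it yields two finite subsets of $G(X,r)$ all of whose products have at least $p$ factorizations, where $p$ is the least prime dividing the order of the permutation group of the solution.

\bigskip

\section{Basics on weak braces and unique products}

This section fixes the terminology and collects the elementary properties of $u(G)$ and $w(G)$.
\medskip

A semigroup is \emph{inverse} if each element $a$ has exactly one element $x$ with $axa=a$ and $xax=x$. Equivalently, it is regular and its idempotents commute, see \cite{La98}.

\begin{defin}[\cite{CMMS22}]
A \emph{weak brace} is a triple $(S,+,\circ)$, with $(S,+)$ and $(S,\circ)$ inverse semigroups, satisfying
\begin{align*}
a\circ(b+c)=a\circ b-a+a\circ c\qquad\text{and}\qquad a\circ a^-=-a+a,
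\end{align*}
for all $a,b,c\in S$. Here, $-a$ and $a^-$ denote the additive and the multiplicative inverse of $a$. We set $\lambda_a(b):=-a+a\circ b$.
\end{defin}

\noindent The two semigroups have the same idempotents. If there is only one idempotent, $S$ is a \emph{skew brace} \cite{GuVe17}. Any group is the multiplicative group of a skew brace, since one may let the two operations coincide.\\
\textbf{Convention.} The product in a group, or in the multiplicative group of a skew brace, is written by juxtaposition, and its identity is denoted by $1$.

\medskip

A strict partial order $\prec$ on a group $G$ is \emph{left-invariant} if $g\prec h$ implies $xg\prec xh$, for all $x,g,h\in G$. Such orders correspond to the subsemigroups $M$ of $G$, possibly empty, with $1\notin M$, via $g\prec h\iff g^{-1}h\in M$. We call $M$ the \emph{cone} of the order. The \emph{width} of the order is the supremum of the sizes of its finite antichains.

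\begin{defin}
Let $G$ be a group. A \emph{factorization} of $g\in AB$ is a pair $(a,b)\in A\times B$ with $g=ab$. We denote by $u(G)$ the least integer $k$ such that, for all non-empty finite $A,B\subseteq G$, some element of $AB$ has at most $k$ factorizations, and we set $u(G)=\infty$ if there is no such integer. We denote by $w(G)$ the least width, possibly $\infty$, of a left-invariant partial order on $G$.
\end{defin}

\noindent Thus, $u(G)=1$ is the unique product property, while $w(G)=1$ means that $G$ is \emph{left-orderable}.

\begin{prop}\label{prop:basic}
Let $G$ be a group. Then, the following hold:
\begin{enumerate}
\item $u(G)\leq w(G)$,
\item $u(H)\leq u(G)$, for every subgroup $H$ of $G$,
\item $u(G)=w(G)=|G|$, if $G$ is finite,
\item $w(G)\leq |G:N|\,w(K)$, if $N$ is a subgroup of finite index and $K$ is a normal subgroup of $N$ with $N/K$ left-orderable.
\end{enumerate}
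\end{prop}
\begin{proof}
$1.$ \ Let $\prec$ be a left-invariant partial order and $g$ a maximal element of $AB$. If $(a_1,b_1),\dots,(a_n,b_n)$ are the factorizations of $g$, the elements $b_i$ are distinct. They form an antichain, because $b_i\prec b_j$ would give $g=a_ib_i\prec a_ib_j\in AB$.\\
$2.$ \ Finite subsets of $H$ are finite subsets of $G$.\\
$3.$ \ Taking $A=B=G$ we get $|G|\leq u(G)$, and clearly $w(G)\leq|G|$.\\
$4.$ \ Fix a left order on $N/K$ and a cone $M$ in $K$ of width $w(K)$. Then, $M\cup\{g\in N\mid gK>K\}$ is a cone in $G$. An antichain for it meets each left coset of $N$ in a subset of a single left coset of $K$, and so in at most $w(K)$ elements.
\end{proof}

\medskip

We use amenability only through F\o lner's condition \cite{Fo55}: a group $G$ is \emph{amenable} if and only if, for every finite $D\subseteq G$ and every $\varepsilon>0$, there is a non-empty finite $F\subseteq G$ such that $|Fd\setminus F|\leq\varepsilon|F|$, for all $d\in D$. Virtually solvable groups and subgroups of amenable groups are amenable.\\
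A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. It is \emph{diffuse} if every non-empty finite subset $A$ has an element $a$ such that $ga\notin A$ or $g^{-1}a\notin A$, for every $g\neq1$.

\bigskip

\section{The weak brace of finite subsets}

In this section, we enlarge a skew brace to a weak brace whose idempotents are its finite subsets. We then single out the \emph{balanced} pairs of idempotents and prove that they exist in the amenable case.
\medskip

The next structure is a semidirect product in the sense of \cite[Section 4]{CMMS22}. Its multiplicative semigroup is well known, since it contains the Birget-Rhodes expansion of the group, see \cite{Sz89,Ex98}.

\begin{prop}\label{prop:F}
Let $G$ be a skew brace and $\F(G)$ the set of pairs $(A,g)$, with $A$ a finite subset of $G$ and $g\in G$. Then, $\F(G)$ is a weak brace with respect to
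\begin{align*}
(A,g)+(B,h):=(A\cup B,\ g+h),\qquad (A,g)\circ(B,h):=(A\cup gB,\ gh).
\end{align*}
Its idempotents are the pairs $(A,1)$, and $\lambda_{(A,g)}(B,1)=(A\cup gB,1)$.
\end{prop}
\begin{proof}
Both operations are associative, and for both of them the idempotents are the pairs $(A,1)$, which commute. The element $s=(A,g)$ has the inverses $-s=(A,-g)$ and $s^-=(g^{-1}A,g^{-1})$. Hence, both semigroups are inverse, and $s\circ s^-=(A,1)=-s+s$. Moreover,
\begin{align*}
s\circ(B,h)-s+s\circ(C,l)=(A\cup gB\cup gC,\ gh-g+gl)=s\circ\big((B,h)+(C,l)\big).
\end{align*}
Lastly, $\lambda_s(B,1)=(A,-g)+(A\cup gB,g)=(A\cup gB,1)$.
\end{proof}

\medskip

From now on, $G$ is a group, regarded as the multiplicative group of a skew brace. We identify $g\in G$ with the unit $(\emptyset,g)$ of $\F(G)$, and a finite set $A$ with the idempotent $(A,1)$. In this notation, the set $E$ of idempotents is a semilattice with
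\begin{align*}
A+B=A\cup B\qquad\text{and}\qquad\lambda_g(A)=gA.
\end{align*}
Only $E$ and this action will be needed, so the choice of the addition on $G$ is irrelevant. Every subset $Y$ of $G$ defines a character $\chi_Y:E\to\{0,1\}$, with $\chi_Y(T)=1$ if and only if $T\subseteq Y$. Indeed,
\begin{align}\label{eq:char}
\chi_Y(T+T')=\chi_Y(T)\,\chi_Y(T'),
\end{align}
for all $T,T'\in E$. If $A,T\in E$ and $T\neq\emptyset$, we put
\begin{align*}
\nu_T(A):=|\{g\in G\mid A+\lambda_g(T)=A\}|=|\{g\in G\mid gT\subseteq A\}|.
\end{align*}
Replacing $g$ by $g^{-1}$, we also have
\begin{align}\label{eq:nu}
\nu_T(A)=\sum_{g\in G}\chi_{gA}(T),
\end{align}
where only finitely many terms are non-zero.

\begin{defin}
Let $D$ be a non-empty finite subset of $G$. A pair $(A_0,A)$ of idempotents of $\F(G)$, with $A_0\subsetneq A$, is \emph{$D$-balanced} if
\begin{align*}
\nu_T(A)-\nu_T(A_0)=|A\setminus A_0|,
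\end{align*}
for every non-empty $T\subseteq D$. The number $|A\setminus A_0|$ is the \emph{gap} of the pair.
\end{defin}

\begin{ex}
In $\Z$, let $A=\{0,\dots,n\}$ and $A_0=\{1,\dots,n\}$. If $T\subseteq A$ is non-empty, exactly one translate of $T$ lies in $A$ but not in $A_0$, namely the one whose least element is $0$. So, $(A_0,A)$ is $A$-balanced with gap $1$. In a finite group $G$, the pair $(\emptyset,G)$ is $G$-balanced with gap $|G|$.
\end{ex}

\medskip

The defining identity extends from one set $T$ to a family of sets.

\begin{lemma}\label{le:incl}
Let $(A_0,A)$ be a $D$-balanced pair with gap $m$, and $T_1,\dots,T_n$ non-empty subsets of $D$, with $n\geq1$. Then, there are exactly $m$ elements $g\in G$ such that $gA$ contains at least one $T_i$ and $gA_0$ contains none of them.
\end{lemma}
\begin{proof}
For $Y\subseteq G$, let $f(Y)=1$ if $Y$ contains some $T_i$, and $f(Y)=0$ otherwise. Write $T_I:=\bigcup_{i\in I}T_i$, where $I$ ranges over the non-empty subsets of $\{1,\dots,n\}$. By \eqref{eq:char},
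\begin{align*}
f(Y)=1-\prod_{i=1}^n\big(1-\chi_Y(T_i)\big)=\sum_I(-1)^{|I|+1}\chi_Y(T_I).
\end{align*}
Since $gA_0\subseteq gA$, the number we are looking for is
\begin{align*}
\sum_{g\in G}\big(f(gA)-f(gA_0)\big)
&=\sum_I(-1)^{|I|+1}\big(\nu_{T_I}(A)-\nu_{T_I}(A_0)\big)&\mbox{by \eqref{eq:nu}}\\
&=m\sum_I(-1)^{|I|+1},
\end{align*}
which equals $m$.
\end{proof}

\medskip

To find balanced pairs, we measure the boundary of an idempotent from the inside and from the outside. For $A,T\in E$, with $T\neq\emptyset$, set
\begin{align*}
\alpha_T(A):=|A|-\nu_T(A),\qquad\beta_T(A):=|AT^{-1}|-|A|.
\end{align*}
Note that $|AT^{-1}|$ is the number of elements $g$ such that $gT$ meets $A$. Both functions vanish at $\emptyset$, and they do not change when $A$ is replaced by $\lambda_g(A)$.

\begin{lemma}\label{le:minimal}
Let $G$ be amenable, $k\geq1$ an integer, $T_1,\dots,T_n$ non-empty finite subsets of $G$, and $c_1,\dots,c_n$ positive multiples of $k$. Set $\alpha:=\sum_ic_i\alpha_{T_i}$ and $\beta:=\sum_ic_i\beta_{T_i}$. Then, there are non-empty $A,C\in E$ such that
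\begin{enumerate}
\item $\alpha(A\setminus Z)\geq\alpha(A)$, for every non-empty $Z\subseteq A$ with $|Z|\leq k$,
\item $\beta(C\setminus Z)\geq\beta(C)$, for every non-empty $Z\subseteq C$ with $|Z|\leq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\varepsilon>0$ with $\varepsilon\sum_ic_i|T_i|<1$, and a non-empty finite set $F$ such that $|Fd\setminus F|\leq\varepsilon|F|$, for every $d$ in one of the sets $T_i^{-1}T_i$ or $T_i^{-1}$. Let $T$ be one of the $T_i$ and fix $t_0\in T$. The map $g\mapsto gt_0$ shows that $\nu_T(F)$ is the number of elements $x\in F$ with $xt_0^{-1}T\subseteq F$. Thus,
\begin{align*}
\alpha_T(F)&\leq\sum_{t\in T}|Ft_0^{-1}t\setminus F|\leq\varepsilon|T||F|,\\
\beta_T(F)&\leq\sum_{t\in T}|Ft^{-1}\setminus F|\leq\varepsilon|T||F|.
\end{align*}
It follows that $\alpha(F)<|F|$ and $\beta(F)<|F|$.\\
$1.$ \ Let $A$ be a subset of $F$ which is minimal, under inclusion, subject to $\alpha(A)<|A|$. It is non-empty, since $\alpha(\emptyset)=0$. If $Z\subseteq A$ and $1\leq|Z|\leq k$, minimality gives
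\begin{align*}
\alpha(A\setminus Z)\geq|A\setminus Z|\geq|A|-k>\alpha(A)-k.
\end{align*}
All the values of $\alpha$ are multiples of $k$, hence $\alpha(A\setminus Z)\geq\alpha(A)$.\\
$2.$ \ The same argument applies to a subset $C$ of $F$ which is minimal subject to $\beta(C)<|C|$.
\end{proof}

\medskip

The following proposition is the only place in which the hypothesis on factorizations is used.

\begin{prop}\label{prop:balanced}
Let $G$ be an amenable group with $u(G)\leq k<\infty$, and $D$ a non-empty finite subset of $G$. Then, there is a $D$-balanced pair $(A_0,A)$ with gap at most $k$ and $1\in A\setminus A_0$.
\end{prop}
\begin{proof}
Let $T_1,\dots,T_n$ be all the non-empty subsets of $D$. Put $L:=k|D|+1$ and $c_i:=kL^i$, and take $A$ and $C$ as in Lemma \ref{le:minimal}. Some $\gamma\in AC^{-1}$ has at most $k$ factorizations, and these correspond bijectively to the elements of $A\cap\gamma C$. The conclusions of Lemma \ref{le:minimal} remain true for left translates of $A$ and of $C$. Hence, after translating the two sets, we may assume that $Z:=A\cap C$ satisfies
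\begin{align*}
1\in Z\qquad\text{and}\qquad|Z|\leq k.
\end{align*}
For each $i$, consider
\begin{align*}
p_i&:=|\{g\in G\mid gT_i\subseteq A,\ gT_i\cap Z\neq\emptyset\}|,\\
q_i&:=|\{g\in G\mid\emptyset\neq gT_i\cap C\subseteq Z\}|.
\end{align*}
If $gT_i\subseteq A$, then $gT_i\cap C=gT_i\cap Z$. Therefore, $p_i\leq q_i$. Directly from the definitions,
\begin{align*}
\alpha_{T_i}(A\setminus Z)-\alpha_{T_i}(A)=p_i-|Z|,\qquad
\beta_{T_i}(C\setminus Z)-\beta_{T_i}(C)=|Z|-q_i.
\end{align*}
So, the two assertions of Lemma \ref{le:minimal} yield
\begin{align*}
0\leq\sum_ic_i\,(p_i-|Z|)\leq\sum_ic_i\,(q_i-|Z|)\leq0,
\end{align*}
whence $\sum_iL^i(p_i-|Z|)=0$. Since $0\leq p_i\leq|Z||T_i|$, each integer $p_i-|Z|$ has absolute value less than $L$. If these integers were not all zero, the first non-zero one would be divisible by $L$, which is impossible. Thus, $p_i=|Z|$, for every $i$.\\
Now, set $A_0:=A\setminus Z$. As $p_i=\nu_{T_i}(A)-\nu_{T_i}(A_0)$, the pair $(A_0,A)$ is $D$-balanced with gap $|Z|$.
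\end{proof}

\bigskip

\section{The partial order associated to a pair of subsets}

In this section, we pass from pairs of idempotents of $\F(G)$ to pairs of arbitrary subsets of $G$, that is, to pairs of characters of $E$. Each such pair defines a left-invariant partial order, and balanced pairs allow us to bound its width. This proves the main theorem.
\medskip

Let $\Omega$ be the set of pairs $(P_0,P)$ of subsets of $G$ such that $P_0\subseteq P$ and $1\in P\setminus P_0$. It is closed in $\{0,1\}^G\times\{0,1\}^G$, so it is compact for the product topology.

\begin{lemma}\label{le:order}
Let $(P_0,P)\in\Omega$ and define
\begin{align*}
g\prec h\quad\iff\quad gP\subseteq hP_0,
\end{align*}
for all $g,h\in G$. Then, the following hold:
\begin{enumerate}
\item $\prec$ is a left-invariant strict partial order on $G$,
\item if $\{g_0,\dots,g_k\}$ is an antichain, there are elements $x_{ij}\in G$ such that
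\begin{align}\label{eq:witness}
x_{ij}\in g_iP\setminus g_jP_0,\qquad\text{for all } 0\leq i,j\leq k.
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
$1.$ \ Left invariance is immediate. The relation is irreflexive, since $P\not\subseteq P_0$. If $g\prec h\prec l$, then $gP\subseteq hP_0\subseteq hP\subseteq lP_0$, so it is transitive.\\
$2.$ \ For all $i$ and $j$, equal or not, we have $g_i\not\prec g_j$. This means that $g_iP\setminus g_jP_0$ is non-empty.
\end{proof}

\medskip

\begin{theor}\label{th:main}
Let $G$ be an amenable group. Then, $u(G)=w(G)$.
\end{theor}
\begin{proof}
By Proposition \ref{prop:basic}-$1.$, it is enough to exclude that $u(G)\leq k<w(G)$, for some integer $k$. Suppose that this happens.\\
Call \emph{pattern} a family $\pi$ consisting of distinct elements $g_0,\dots,g_k$ of $G$ and of arbitrary elements $x_{ij}$ of $G$, with $0\leq i,j\leq k$. Let $U_\pi$ be the set of pairs in $\Omega$ which satisfy \eqref{eq:witness}. It is open, because it is defined by finitely many membership conditions. Since $w(G)>k$, the order associated to any pair in $\Omega$ has an antichain with $k+1$ elements. By Lemma \ref{le:order}, the sets $U_\pi$ cover $\Omega$, and so finitely many of them do. Let $D$ be the finite set of all the elements $x_{ij}$ occurring in these finitely many patterns.\\
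By Proposition \ref{prop:balanced}, there is a $D$-balanced pair $(A_0,A)\in\Omega$ with gap $m\leq k$. It lies in $U_\pi$, for one of the chosen patterns $\pi$. For this pattern, put
\begin{align*}
T_i:=\{x_{i0},\dots,x_{ik}\}\subseteq D,\qquad 0\leq i\leq k.
\end{align*}
Fix $j$. By \eqref{eq:witness}, the set $g_jA$ contains $T_j$. On the other hand, $g_jA_0$ contains no $T_i$, because $x_{ij}\notin g_jA_0$. Hence, each of the $k+1$ elements $g_0,\dots,g_k$ is counted in Lemma \ref{le:incl}. This gives $k+1\leq m\leq k$, a contradiction.
\end{proof}

\medskip

\begin{cor}\label{cor:amenable}
Let $G$ be an amenable group. Then, the following are equivalent:
\begin{enumerate}
\item $G$ has the unique product property,
\item $G$ is diffuse,
\item $G$ is left-orderable,
\item $G$ is locally indicable.
\end{enumerate}
\end{cor}
\begin{proof}
In any group, $4.$ implies $3.$ by \cite{BuHa72}, while $3.$ implies $2.$ and $2.$ implies $1.$ by \cite{Bo00}. By Theorem \ref{th:main}, $1.$ implies $3.$ Finally, left-orderable amenable groups are locally indicable by \cite{Mo06}.
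\end{proof}

\medskip

\begin{rems}\hspace{1mm}
\begin{enumerate}
\item By Proposition \ref{prop:basic}-$2.$, every amenable subgroup of a unique product group is locally indicable. In particular, a group fails to have unique products as soon as it contains a non-trivial finitely generated amenable subgroup with finite abelianization.
\item The implication from $2.$ to $4.$ is the theorem of Linnell and Witte Morris \cite{LiMo14}, which is not used in the proof above.
\item Amenability cannot be dropped from Theorem \ref{th:main}. In the appendix to \cite{KiRa16}, Dunfield gives a hyperbolic $3$-manifold group which is diffuse and not left-orderable, so that $u(G)=1<w(G)$. Our argument does not decide whether non-amenable unique product groups are diffuse.
\end{enumerate}
\end{rems}

\bigskip

\section{Unique products in virtually abelian groups}

This section is devoted to computing $u(G)$ for finitely generated virtually abelian groups. By Theorem \ref{th:main}, this amounts to understanding their partial orders of finite width.
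\medskip

In the next formula, the group $K$ has smaller Hirsch length than $G$. Together with Proposition \ref{prop:basic}-$3.$, the formula therefore determines $u(G)$ recursively.

\begin{theor}\label{th:va}
Let $G$ be an infinite finitely generated group with a free abelian normal subgroup $\Lambda$ of finite index. Then,
\begin{align*}
u(G)=\min_{(N,K)}\,|G:N|\;u(K),
\end{align*}
where $\Lambda\leq N\leq G$ and $K$ is a normal subgroup of $N$ such that $N/K$ is non-trivial and free abelian.
\end{theor}
\begin{proof}
All the groups involved are amenable, so we may replace $u$ by $w$. By Proposition \ref{prop:basic}-$4.$, we have $w(G)\leq|G:N|\,w(K)$, for each pair $(N,K)$. In particular, the pair $(\Lambda,1)$ shows that $w:=w(G)$ is finite. Fix a left-invariant partial order of width $w$, with cone $M$. We look for a pair satisfying $|G:N|\,w(K)\leq w$.\\
If $1\neq x\in\Lambda$, two of the elements $1,x,\dots,x^w$ are comparable, so $M$ contains a positive power of $x$ or of $x^{-1}$. Since $\Lambda$ is abelian, it follows that
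\begin{align*}
M':=\{x\in\Lambda\mid x^j\in M,\ \text{for some } j\geq1\}
\end{align*}
is the cone of a total order on $\Lambda$. As $\Lambda$ is finitely generated, it has a largest proper convex subgroup, and the quotient by it embeds in $\R$ by H\"older's theorem. We obtain a non-zero homomorphism $\xi:\Lambda\to\R$ which is non-negative on $M'$. In particular, $\xi(x)>0$ implies $x\in M'$. Let
\begin{align*}
N:=\{g\in G\mid\xi(gxg^{-1})=\xi(x),\ \text{for every } x\in\Lambda\},
\end{align*}
a subgroup containing $\Lambda$.\\
We claim that $M\subseteq N$. Let $g\in M$, choose $n\geq2$ with $g^n\in\Lambda$, and set $\xi'(x):=\xi(gxg^{-1})$. If $x\in M\cap\Lambda$ and $j\geq1$, then
\begin{align*}
(gxg^{-1})^jg^n=gx^jg^{n-1}\in M\cap\Lambda,
\end{align*}
and so $j\xi'(x)+\xi(g^n)\geq0$. Letting $j$ grow, we get $\xi'(x)\geq0$. Thus, $\xi'$ is non-negative on $M'$, hence at every $x\in\Lambda$ with $\xi(x)>0$. Regard $\xi$ and $\xi'$ as linear forms on $\Lambda\otimes\R$. By density of the rational points, $\xi'$ is non-negative on the half-space $\xi>0$, so $\xi'=c\,\xi$ with $c\geq0$. Since $g^n$ centralizes $\Lambda$, we have $c^n=1$. Therefore, $c=1$ and $g\in N$.\\
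Now, compose the transfer $N\to\Lambda$ with $\xi$. The resulting homomorphism $N\to\R$ restricts to $|N:\Lambda|\,\xi$ on $\Lambda$, so it is non-zero. If $K$ is its kernel, $N/K$ is non-trivial and free abelian. The restriction of our order to $K$ has an antichain $Y$ with $w(K)$ elements. By the claim, elements of distinct left cosets of $N$ are incomparable. Hence, the union of the sets $gY$, with $g$ in a left transversal of $N$, is an antichain, and $|G:N|\,w(K)\leq w$.
\end{proof}

\medskip

\begin{cor}\label{cor:prime}
Let $G$ be a torsion-free group with an abelian normal subgroup $\Lambda$ of finite index. If $G$ is not left-orderable, then
\begin{align*}
p\leq u(G)\leq|G:\Lambda|,
\end{align*}
where $p$ is the least prime dividing $|G:\Lambda|$.
\end{cor}
\begin{proof}
Torsion-free abelian groups are left-orderable, so the upper bound follows from Proposition \ref{prop:basic}. By \cite{BuHa72}, $G$ has a non-trivial finitely generated subgroup $H$ which does not map onto $\Z$. Apply Theorem \ref{th:va} to $H$ and $H\cap\Lambda$. Every pair $(N,K)$ has $N\neq H$, and $|H:N|$ divides $|G:\Lambda|$. Thus, $u(G)\geq u(H)\geq p$.
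\end{proof}

\medskip

The lower bound is attained for every prime, as the following examples show.

\begin{exs}\hspace{1mm}
\begin{enumerate}
\item Promislow's group
\begin{align*}
\Gamma=\langle x,y\mid x^{-1}y^2x=y^{-2},\ y^{-1}x^2y=x^{-2}\rangle
\end{align*}
is torsion-free and has finite abelianization. Its subgroup $\langle x,y^2,(xy)^2\rangle\cong\Z^2\rtimes\Z$ is left-orderable and has index $2$. Hence, $u(\Gamma)=2$.
\item Let $p$ be an odd prime. By \cite{HiSa86}, there is a Bieberbach group $G$ with holonomy group $G/\Lambda\cong C_p\times C_p$ and finite abelianization. It is not left-orderable by Corollary \ref{cor:amenable}, so $u(G)\geq p$. A subgroup of index $p$ containing $\Lambda$ has cyclic holonomy, so it is diffuse by \cite[Theorem 3.5]{KiRa16}, hence left-orderable. Therefore, $u(G)=p$. The group $G$ contains no copy of $\Gamma$, since Corollary \ref{cor:prime} would then give $u(\Gamma)\geq p$. Thus, a search for Promislow subgroups cannot detect its lack of unique products.
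\end{enumerate}
\end{exs}

\bigskip

\section{Structure groups of finite solutions}

In this last section, we characterize the finite bijective non-degenerate solutions whose structure group has the unique product property, starting with the involutive ones.
\medskip

Let $(X,r)$ be a finite involutive non-degenerate solution. Identifying $x$ and $y$ whenever $\sigma_x=\sigma_y$ produces another such solution, the \emph{retraction} of $(X,r)$. The solution is \emph{multipermutation} if repeated retraction leads to a single point, and \emph{irretractable} if the maps $\sigma_x$ are pairwise distinct. Its \emph{permutation group} is $\G(X,r):=\langle\sigma_x\mid x\in X\rangle$. We need two known results.
\begin{itemize}
\item[(a)] The group $G(X,r)$ is torsion-free, and $x\mapsto\sigma_x$ extends to a homomorphism from $G(X,r)$ onto $\G(X,r)$ with free abelian kernel \cite{GaVa98,ESS99}.
\item[(b)] The group $G(X,r)$ is left-orderable if and only if $(X,r)$ is multipermutation \cite{BaCeVe18}.
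\end{itemize}

\begin{theor}\label{th:ybe}
Let $(X,r)$ be a finite involutive non-degenerate solution. Then, the following hold:
\begin{enumerate}
\item $G(X,r)$ has the unique product property if and only if $(X,r)$ is multipermutation,
\item if $(X,r)$ is not multipermutation and $p$ is the least prime dividing $|\G(X,r)|$, there are non-empty finite subsets $A,B$ of $G(X,r)$ such that every element of $AB$ has at least $p$ factorizations.
\end{enumerate}
In particular, if $(X,r)$ is irretractable and $|X|>1$, then $G(X,r)$ does not have the unique product property.
\end{theor}
\begin{proof}
$1.$ \ By (a), the group $G(X,r)$ is virtually abelian, hence amenable. The assertion follows from Corollary \ref{cor:amenable} and (b).\\
$2.$ \ By (b), the group $G(X,r)$ is not left-orderable. Corollary \ref{cor:prime}, applied to the kernel in (a), gives $u(G(X,r))\geq p$, which is the required statement.\\
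Lastly, an irretractable solution coincides with its retraction, so it is not multipermutation when $|X|>1$.
\end{proof}

\medskip

If $r$ is only assumed to be bijective and non-degenerate, the canonical map $X\to G(X,r)$ need not be injective. Its image carries an induced solution, the \emph{injectivization} of $(X,r)$, which has the same structure group. Jespers, Kubat, Van Antwerpen, and Vendramin \cite{JKVV21} proved that, for finite $X$, the group $G(X,r)$ is torsion-free if and only if the injectivization is involutive.

\begin{cor}
Let $(X,r)$ be a finite bijective non-degenerate solution. Then, $G(X,r)$ has the unique product property if and only if the injectivization of $(X,r)$ is involutive and multipermutation.
\end{cor}
\begin{proof}
A unique product group is torsion-free, by $2.$ and $3.$ in Proposition \ref{prop:basic}. Hence, each of the two conditions forces the injectivization to be involutive, and Theorem \ref{th:ybe} applies to it.
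\end{proof}

\bigskip

\end{document}
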